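# Marked length spectrum rigidity for two-dimensional complexes with wide links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact, nonpositively curved, piecewise Riemannian 2-complex without free edges is determined by its marked length spectrum if its vertex links have girth $>2\pi$. The competing complex may have any topology and need not satisfy this strict inequality. In particular, an open dense set of the negatively curved metrics on any such complex is rigid. For hyperbolic fundamental groups the condition on links can be weakened.

## 1. Introduction

Suppose $X$ is a compact, locally CAT(0) space. Each free homotopy class of loops has a shortest member, and recording its length gives the *marked length spectrum* $l_X:\pi_1(X)\to\mathbb R$. This function determines a metric graph without leaves, and it determines a closed Riemannian surface of nonpositive curvature. The next case is the following.

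**Question 1.1.** *Is a compact, negatively curved 2-complex without free edges determined up to isometry by its marked length spectrum?*

We answer this for an open dense set of metrics on every such complex.

By a *triangle complex* we mean a finite connected union of triangles with three properties.

- Each triangle has a Riemannian metric of curvature $\le 0$, smooth up to the boundary, with geodesic sides and angles in $(0,\pi)$. Sides are attached to edges by isometries.
- At least two sides are attached to every edge.
- The link of every vertex has girth at least $2\pi$. The link is the metric graph with one arc for each corner at the vertex, of length equal to its angle.

Convex geodesic polygons may be used in place of triangles, since cutting along diagonals does not change the links.

Call a link *wide* if there is $\delta>0$ such that, whenever $d(p,p')\le\delta$, some minimizing path of length $\pi+2\delta$ starts at $p$ and passes through $p'$. Every link of girth $>2\pi$ is wide. So are many links of girth $2\pi$, such as a large toroidal grid with edges of length $\pi/2$. A circle is wide exactly when it is longer than $2\pi$.

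**Theorem 1.** *Let $X$ and $Y$ be triangle complexes. Assume that $\pi_1(X)$ is word hyperbolic and that every vertex of $X$ has wide link. Then every isomorphism $\varphi:\pi_1(X)\to\pi_1(Y)$ with $l_Y\circ\varphi=l_X$ is induced by an isometry $X\to Y$.*

The curvature may vary in both spaces, and $Y$ is not assumed homeomorphic to $X$. Under the strict link condition the hypothesis on the group is automatic.

**Corollary 2.** *(a) The conclusion of Theorem 1 holds whenever all vertex links of $X$ have girth $>2\pi$.*

*(b) Fix a finite complex, and consider the metrics which make it a triangle complex with negatively curved triangles. Those to which (a) applies form an open dense subset in the $C^\infty$ topology.*

This is not a complete answer to Question 1.1. Links of diameter $\pi$, including those of smooth points and of buildings, are not wide. We claim nothing when both complexes have a vertex whose link is not wide.

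The rigidity problem for manifolds goes back to Burns and Katok [BK85]. Otal [Ota90] and Croke [Cro90] solved it for negatively curved surfaces, and Croke, Fathi and Feldman [CFF92] treated nonpositive curvature. Cone points of angle $>2\pi$ were allowed by Hersonsky and Paulin [HP97] in negative curvature, by Bankovic and Leininger [BL18] for flat metrics, and by Constantine [Con18] in nonpositive curvature. The case of graphs is due to Alperin and Bass [AB87] and to Culler and Morgan [CM87].

For branching 2-complexes, earlier results concern special families. Constantine and Lafont [CL19] treat quotients of Fuchsian buildings when one metric is piecewise hyperbolic with non-singular vertices and the other obeys a curvature bound. Wu [Wu23] treats surfaces glued along disjoint closed geodesics. Both papers compare two metrics on one complex, and both concern metrics outside the scope of Theorem 1. Beyrer and Fioravanti [BF19] prove rigidity results for cube complexes with their combinatorial metrics. For general geodesically complete CAT($-1$) spaces, Biswas [Bis15] obtains a $(1,\log 2)$-quasi-isometry between the universal covers.

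Our plan is that of [Con18]. One locates the singular points from data at infinity, applies Otal's argument to the geodesics that miss them, and assembles an isometry one triangle at a time. For surfaces the first step, due to [BL18], uses the circular order at infinity. A complex has no such order, and its geodesics branch. We instead find the vertices by a maximum principle (Section 4), working with the distance between points of the two spaces used by Biswas [Bis15, Bis17]. This recovers the cell structure (Section 5). We then unfold the complex into closed cone surfaces. These need not be $\pi_1$-injective, but we show that they inherit equal Liouville currents (Section 6). Sections 7 and 8 adapt Otal's argument and finish the proof.

## 2. Geodesics in triangle complexes

This section contains standard material; see [BB95, §2] and [BH99, Part II].

Let $L$ be a finite metric graph of girth $\ge2\pi$ in which all valences are at least two. Different components are at distance $\infty$. Points $p,q$ are *antipodal* if $d(p,q)\ge\pi$. A path is *reduced* if it is locally injective.

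**Lemma 2.1.** *(a) Reduced paths can be prolonged, and those of length at most $\pi$ are minimizing.*

*(b) Open balls of radius $\pi$ are trees. Hence every embedded circle contains an antipode of any given point.*

*(c) If $p\ne p'$, some point is antipodal to $p$ and not to $p'$.*

*Proof.* Part (a) is immediate. If a circle lay in the open $\pi$-ball about $p$, its farthest point from $p$ would be joined to $p$ by two reduced paths shorter than $\pi$. This proves (b). For (c), take $p'$ itself if $d(p,p')\ge\pi$. Otherwise prolong the segment from $p$ through $p'$ to length $\pi$. ∎

The universal cover $\tilde X$ of a triangle complex is CAT(0), and its closed triangles are embedded and convex. Each point $x$ has a link $L_x$ as above. If $x$ is not a vertex, $L_x$ consists of arcs of length $\pi$ with common endpoints, and has diameter $\pi$.

Write $\lambda_x(z)\in L_x$ for the direction from $x$ to a point $z\neq x$, possibly at infinity, and put $d_x(z,z')=d(\lambda_xz,\lambda_xz')$. The angle $\angle_x(z,z')$ equals $\min(\pi,d_x(z,z'))$. A geodesic arriving at $x$ can be continued in exactly the antipodal directions. The map $\lambda_x$ is continuous and sends the boundary at infinity $\partial$ onto $L_x$.

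Assume now that $\tilde X$ is Gromov hyperbolic, and fix a base point $o$. For $\xi\in\partial$ let
$$f_x(\xi)=\lim_{z\to\xi}\big(d(x,z)-d(o,z)\big).$$
This Busemann function is continuous in $(x,\xi)$ and convex in $x$. We have
$$f_{x'}(\xi)\ge f_x(\xi)-d(x,x')\cos\angle_x(x',\xi),\tag{2.1}$$
with equality to first order as $x'\to x$ along a geodesic. Also
$$f_x(\xi)-f_{x'}(\xi)\le d(x,x'),\quad\text{with equality if and only if }x'\in[x,\xi).\tag{2.2}$$
Since geodesics extend, $d(x,x')=\max_\partial|f_x-f_{x'}|$.

Distinct points $\xi,\eta\in\partial$ are joined by a geodesic. Define
$$G(\xi,\eta)=\min_x\big(f_x(\xi)+f_x(\eta)\big),\qquad \epsilon_x(\xi,\eta)=f_x(\xi)+f_x(\eta)-G(\xi,\eta)\ge0 .$$
By (2.1), $\epsilon_x(\xi,\eta)=0$ if and only if $\xi$ and $\eta$ are *antipodal at $x$*, meaning that $d_x(\xi,\eta)\ge\pi$.

If $z_n\to\xi$ and $z_n'\to\eta$, the segments $[z_n,z_n']$ subconverge to a geodesic from $\xi$ to $\eta$. Splitting them at a convergent sequence of points gives
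$$d(z_n,z_n')-d(o,z_n)-d(o,z_n')\to G(\xi,\eta).\tag{2.3}$$
In particular $G$ is continuous off the diagonal.

## 3. The boundary at infinity

From now on $X$ and $Y$ are as in Theorem 1. We identify both fundamental groups with $\Gamma$, and both boundaries with $\partial=\partial\Gamma$. This set is infinite, since it maps onto the links. The first lemma is Otal's theorem that lengths determine cross ratios [Ota92]. We include a proof for our setting.

**Lemma 3.1.** *There is a continuous function $c$ on $\partial$ with $G^Y(\xi,\eta)-G^X(\xi,\eta)=c(\xi)+c(\eta)$.*

*Proof.* Every pair of distinct points $(\xi,\eta)$ is the limit of $(k_n,k_n^{-1})$ for some sequence in $\Gamma$. In either space, after passing to a subsequence, points $x_n$ on axes of the $k_n$ converge to a point on a geodesic from $\xi$ to $\eta$. Hence
$$l(k_n)-d(o,k_no)=\big[d(x_n,k_nx_n)-d(o,k_nx_n)\big]+\big[d(x_n,k_n^{-1}o)-d(o,k_n^{-1}o)\big]\to G(\xi,\eta).$$
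Put $H=G^Y-G^X$ and $D(k)=d_X(o,ko)-d_Y(o',ko')$, where $o'$ is the base point of $\tilde Y$. Equality of the spectra gives $D(k_n)\to H(\xi,\eta)$.

Take distinct $\xi,\eta,\alpha,\beta$, and sequences with $(a_n,a_n^{-1})\to(\xi,\alpha)$ and $(b_n,b_n^{-1})\to(\eta,\beta)$. Then $k_n=a_nb_n^{-1}$ satisfies $(k_n,k_n^{-1})\to(\xi,\eta)$. Since $d(o,k_no)=d(a_n^{-1}o,b_n^{-1}o)$, equation (2.3) gives $D(k_n)-D(a_n)-D(b_n)\to-H(\alpha,\beta)$. Thus
$$H(\xi,\eta)+H(\alpha,\beta)=H(\xi,\alpha)+H(\eta,\beta).$$
It follows that $c(\xi)=\frac12\big(H(\xi,\alpha)+H(\xi,\beta)-H(\alpha,\beta)\big)$ is independent of $\alpha,\beta$ and has the required properties. ∎

Replace $f_y$ by $f_y-c$ for all $y\in\tilde Y$. The two spaces now have the same function $G$.

For $g\in\Gamma$, the function $\kappa_g(\xi)=f_{gx}(g\xi)-f_x(\xi)$ does not depend on the point $x$ of a given space. It is the same for both spaces, because $\kappa_g(\xi)+\kappa_g(\eta)=G(g\xi,g\eta)-G(\xi,\eta)$. Therefore $f_x=f_y$ implies $f_{gx}=f_{gy}$.

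For $x\in\tilde X$ and $y\in\tilde Y$ set
$$u=f_x-f_y,\qquad \rho=\max|u|,\qquad A=\{u=\rho\},\qquad B=\{u=-\rho\}.$$
For $\xi\ne\eta$ we have
$$u(\xi)+u(\eta)=\epsilon_x(\xi,\eta)-\epsilon_y(\xi,\eta).\tag{3.1}$$
The relation between extrema and antipodes in the next lemma is due to Biswas [Bis15, Bis17].

**Lemma 3.2.** *The sets $A$ and $B$ are nonempty, and the following hold.*

*(a) Every antipode at $x$ of a point of $A$ lies in $B$. Every antipode at $y$ of a point of $B$ lies in $A$.*

*(b) Points $\xi\in A$ and $\eta\in B$ are antipodal at $x$ if and only if they are antipodal at $y$.*

*(c) If $\xi\in A$ and $\lambda_y\xi'=\lambda_y\xi$, then $\xi'\in A$ and $\lambda_x\xi'=\lambda_x\xi$.*

*Proof.* By (3.1), $u(\xi)+u(\eta)\le0$ for pairs antipodal at $x$, and $u(\xi)+u(\eta)\ge0$ for pairs antipodal at $y$. Hence $\max u=-\min u=\rho$, and (a) follows. Part (b) is immediate from (3.1).

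For (c), let $\eta$ be any antipode of $\xi$ at $x$. Then $\eta\in B$, and $\eta$ is antipodal at $y$ to $\xi$, hence to $\xi'$. So $\xi'\in A$, and $\eta$ is antipodal to $\xi'$ at $x$. Now apply Lemma 2.1(c). ∎

## 4. Vertices

This section contains the main step.

**Theorem 4.1.** *For every vertex $v$ of $\tilde X$ there is a point $v'\in\tilde Y$ with $f_{v'}=f_v$.*

Fix $v$, and take $\delta\in(0,1)$ as in the definition of a wide link. We use the notation of Section 3 with $x=v$, writing $\rho(y)$, $A_y$ and $B_y$. Put
$$\Lambda(y)=\lambda_v(A_y)\subset L_v .$$
The function $\rho$ is 1-Lipschitz and proper on $\tilde Y$. It is convex because $\rho(y)=\max(f_y-f_v)$. Limits of maximizers are maximizers, so the compact sets $A_y$ and $\Lambda(y)$ are upper semicontinuous in $y$.

**Lemma 4.2.** *Suppose $\xi,\xi'\in A_y$ and $0<d_v(\xi,\xi')\le\delta$. Then $y$ is a vertex of $\tilde Y$, and $A_y$ is a neighborhood of $\xi$ in $\partial$.*

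*Proof.* Let $r=d_v(\xi,\xi')$. Choose a minimizing path $\sigma:[0,\pi+2\delta]\to L_v$ with $\sigma(0)=\lambda_v\xi$ and $\sigma(r)=\lambda_v\xi'$. Let
$$I=\sigma([\pi+r/2,\ \pi+2\delta]).$$
Every point of $I$ is at distance $>\pi$ from $\lambda_v\xi$. One endpoint of $I$ is antipodal to $\lambda_v\xi'$ and the other is not. By Lemma 3.2, the compact set $E=\lambda_v^{-1}(I)\subset\partial$ lies in $B_y$, and $d_y(\xi,\cdot)\ge\pi$ on $E$.

Suppose that $d_y(\xi,\cdot)=\pi$ on all of $E$. Spheres in a finite graph are finite, so $\lambda_y$ is locally constant on $E$. The set $E'$ of points of $E$ antipodal to $\xi'$ at $y$ is therefore open and closed in $E$. By Lemma 3.2(b), $E'$ is also the set of points of $E$ antipodal to $\xi'$ at $v$. Hence $\lambda_v(E')$ and $\lambda_v(E\setminus E')$ split the arc $I$ into two disjoint nonempty closed sets, which is impossible.

So some $\eta\in B_y$ has both $d_v(\xi,\eta)>\pi$ and $d_y(\xi,\eta)>\pi$. In particular $y$ is a vertex. Every $\xi''$ near $\xi$ is antipodal to $\eta$ at both $v$ and $y$, so $\xi''\in A_y$ by (3.1). ∎

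**Lemma 4.3.** *Suppose $\rho>0$ everywhere. Then there are $y\in\tilde Y$, $\xi\in A_y$ and $\eta\in B_y$ such that $d_y(\xi,\eta)<\pi$ and the component of $\lambda_v\xi$ in $\Lambda(y)$ is more than a point.*

*Proof.* Let $K=\{y:\operatorname{diam}\Lambda(y)\ge\delta\}$, a closed set. If $y\notin K$ is not a vertex, then $\Lambda(y)$ is a single point by Lemma 4.2.

*The set $K$ is bounded.* For $\zeta\in A_y$ we have $f_{o'}(\zeta)-f_y(\zeta)\ge d(o',y)-2\rho(o')$. So the Gromov product of $y$ and $\zeta$ at $o'$ is at least $d(o',y)-\rho(o')$. The diameter of $A_y$ therefore tends to zero as $y\to\infty$, and so does that of $\Lambda(y)$.

*The set $K$ is nonempty.* Suppose $y\notin K$. Choose $\zeta\in\partial$ with $\lambda_v\zeta$ at distance $\pi+2\delta$ from some point of $\Lambda(y)$. Then $\zeta$ is antipodal to all of $A_y$ at $v$, hence also at $y$. Move $y$ a distance $t$ toward $\zeta$. By (2.1), $u$ decreases by at least $t/2$ on a fixed neighborhood of $A_y$. Outside that neighborhood $u$ is bounded away from $\rho(y)$. So $\rho$ decreases for small $t$. Thus every minimum point of $\rho$ lies in $K$.

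Let $y$ be a point where $\rho|_K$ is largest. By Lemma 2.1(c) there are $\xi_0,\xi\in A_y$ and a point $\eta$ antipodal at $v$ to $\xi_0$ but not to $\xi$. Then $\eta\in B_y$ and $d_y(\eta,\xi)<\pi$. Also $d_y(\eta,\xi)>0$, by Lemma 3.2(c) and the fact that $A_y\cap B_y=\emptyset$.

Prolong the segment of $L_y$ from $\lambda_y\eta$ through $\lambda_y\xi$ to length $\pi$, ending at $\lambda_y\xi'$ for some $\xi'\in\partial$. Then $\xi'\in A_y$ and $d_y(\xi,\xi')<\pi$. Moreover $\lambda_v\xi'\ne\lambda_v\xi$, since only the first is antipodal to $\lambda_v\eta$.

Let $\sigma$ be the segment from $\lambda_y\xi$ to $\lambda_y\xi'$. For small $t$, the points at distance $t$ from $y$ in the directions of $\sigma$ form an arc $\sigma_t$ containing no vertex. Each of these directions makes an angle $<\pi/2$ with $\xi$ or with $\xi'$, so $\rho$ initially increases along it. By convexity, $\rho>\rho(y)$ on $\sigma_t$. Hence $\sigma_t$ misses $K$, and $\Lambda$ is single-valued and continuous on $\sigma_t$.

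The endpoints of $\sigma_t$ lie on the rays $[y,\xi)$ and $[y,\xi')$. By (2.2), $\Lambda$ takes the values $\lambda_v\xi$ and $\lambda_v\xi'$ there. As $t\to0$, the paths $\Lambda(\sigma_t)$ enter every neighborhood of the compact set $\Lambda(y)$. So $\lambda_v\xi$ and $\lambda_v\xi'$ lie in one component of $\Lambda(y)$. ∎

*Proof of Theorem 4.1.* Suppose $\rho>0$ everywhere, and take $y,\xi,\eta$ from Lemma 4.3. Let $C$ be the component of $\lambda_v\xi$ in $\Lambda(y)$, and put $\bar A=\lambda_y(A_y)$. By Lemma 3.2(c), $A_y=\lambda_y^{-1}(\bar A)$, and $\lambda_v$ descends to a continuous map $\bar A\to\Lambda(y)$. Let $\bar C\subset L_y$ be the preimage of $C$. It is closed.

We claim that $\bar C$ is also open. Let $e\in\bar C$. As $C$ has no isolated point, Lemma 4.2 shows that the fiber $\lambda_y^{-1}(e)$ lies in the interior of $A_y$. By compactness of $\partial$, a connected neighborhood of $e$ in $L_y$ lies in $\bar A$. Its image in $\Lambda(y)$ is connected and meets $C$, so it lies in $C$. This proves the claim.

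Thus $\bar C$ contains the whole component of $\lambda_y\xi$ in $L_y$, and in particular it contains $\lambda_y\eta$. So $\eta\in A_y\cap B_y$, which contradicts $\rho(y)>0$. ∎

The point $v'$ is unique, and the map $v\mapsto v'$ is equivariant and preserves distances. Let $V'$ be its image.

**Proposition 4.4.** *For each vertex $v$ there is a homeomorphism $\phi_v:L_v\to L_{v'}$ with $\phi_v\circ\lambda_v=\lambda_{v'}$ on $\partial$. It sends the direction of each other vertex $v_1$ to the direction of $v_1'$. A reduced path has length $\ge\pi$ if and only if its image does.*

*Proof.* Since $\epsilon_v=\epsilon_{v'}$, the same pairs of boundary points are antipodal at $v$ and at $v'$. By Lemma 2.1(c), the quotient maps $\lambda_v$ and $\lambda_{v'}$ have the same fibers. This gives $\phi_v$, which preserves antipodality in both directions.

By (2.2), $v_1\in[v,\xi)$ if and only if $v_1'\in[v',\xi)$, which gives the second statement. Finally, a reduced path has length $\ge\pi$ exactly when it contains an antipode of its starting point. ∎

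There are no other points at which geodesics of $\tilde Y$ can turn by more than $\pi$.

**Lemma 4.5.** *If $y\in\tilde Y\setminus V'$, then $L_y$ is connected and has diameter $\pi$.*

*Proof.* Otherwise we can choose $\xi,\eta$ with $d_y(\xi,\eta)>\pi$. As $V'$ is countable, we may arrange that neither direction points to $V'$. The geodesic through $y$ from $\xi$ to $\eta$ then misses $V'$. It is the only geodesic with these endpoints, since a flat strip along it would force $d_y(\xi,\eta)=\pi$. So $\epsilon_v(\xi,\eta)=\epsilon_{v'}(\xi,\eta)>0$ for every vertex $v$, and a geodesic from $\xi$ to $\eta$ in $\tilde X$ misses all vertices.

Pick a point $x$ on this geodesic in the interior of a triangle. Rotate the geodesic slightly about $x$, follow the same triangles for a long time, and then extend arbitrarily. This produces $\xi_1,\eta_1$, as close as we like to $\xi,\eta$, which are antipodal at $x$ and have $\lambda_x\xi_1\ne\lambda_x\xi$. For any point $z$ of either space,
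$$G(\xi,\eta)+G(\xi_1,\eta_1)-G(\xi,\eta_1)-G(\xi_1,\eta)=\epsilon_z(\xi,\eta_1)+\epsilon_z(\xi_1,\eta)-\epsilon_z(\xi,\eta)-\epsilon_z(\xi_1,\eta_1).$$
The right side is positive for $z=x$ and zero for $z=y$, a contradiction. ∎

## 5. Edges and triangles

We now show that $Y$ carries the cell structure of $X$.

**Lemma 5.1.** *Let $[v_0,v_1]$ be an edge of $\tilde X$. Every ray from $v_0'$ in the direction of $v_1'$ passes through $v_1'$. Near each interior point of $[v_0',v_1']$, the space $\tilde Y$ is a union of half-discs joined along this segment.*

We call these half-discs the *pages* along the segment.

*Proof.* The first statement is true in $\tilde X$, and passes to $\tilde Y$ by Proposition 4.4 and (2.2). So at an interior point $y$ of the segment, the backward direction $p$ has the forward direction $q$ as its only antipode. Every reduced path of length $\pi$ from $p$ thus ends at $q$, and these paths cover $L_y$. By the girth bound, two of them meet only at $p$ and $q$. ∎

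Let $T$ be a triangle of $\tilde X$ with vertices $v_0,v_1,v_2$. Let $\Delta\subset\tilde Y$ be the union of the three segments $[v_i',v_j']$. The corner of $T$ at $v_i$ is mapped by $\phi_{v_i}$ to an arc $\alpha_i$ joining the directions of two sides of $\Delta$. This arc has length in $(0,\pi)$ and no branch point in its interior. In particular $\Delta$ is an embedded circle.

**Proposition 5.2.** *The circle $\Delta$ bounds a convex disc $T'$ whose link at $v_i'$ is $\alpha_i$. It occupies one page along each side. At each point of $T'\setminus\Delta$, the link in $\tilde Y$ is a circle of length $2\pi$.*

*Proof.* We first show that the open side $(v_1',v_2')$ is seen from $v_0'$ in the interior of $\alpha_0$. As $y$ runs along this side, its direction at $v_0'$ travels from one endpoint of $\alpha_0$ to the other. It is never antipodal to the direction of $v_1'$, since $v_0'\notin[v_1',y]$. So it stays in a tree. It never equals the direction of $v_1'$, since Lemma 5.1 would then give $y\in[v_0',v_1']$ or $v_1'\in[v_0',y]$. The same holds for $v_2'$. This proves the assertion, and likewise at the other corners.

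Subdivide $\tilde Y$ so that $\Delta$ is a subcomplex. Since $\tilde Y$ is contractible and two-dimensional, $\Delta$ bounds a unique finite 2-chain mod 2. Let $T'$ be its support. At $z\in T'\setminus\Delta$, the link of $T'$ is a nonzero cycle, so it contains an embedded circle. By Lemma 2.1(b), any geodesic arriving at $z$ can be continued inside $T'$, and by compactness it can be continued until it meets $\Delta$. (This extension property of supports is used in [BKS16].) Hence $z$ lies on a segment from $v_i'$ to the opposite open side, and
$$\lambda_{v_i'}(z)\in\operatorname{int}\alpha_i\qquad(z\in T'\setminus\Delta,\ \ i=0,1,2).\tag{5.1}$$
The link of $T'$ at $v_i'$ is therefore a chain in $\alpha_i$ with the same boundary as $\alpha_i$, so it equals $\alpha_i$. The number of pages that $T'$ occupies is constant along an open side, and it is one near the corners.

Next, $T'\setminus\Delta$ contains no point $v'\in V'$. Otherwise, by (5.1) and Proposition 4.4, the segments $[v_0,v]$ and $[v_1,v]$ would each run through the interior of $T$ to the opposite side. They would cross transversally at a point of $T$, giving two geodesics from that point to $v$.

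By Lemma 4.5, all links at points of $T'\setminus\Delta$ thus have diameter $\pi$. Let $\Sigma$ be the set of these points whose link is not a circle. It is closed in $T'\setminus\Delta$ and stays away from $\Delta$, so it is compact.

Suppose $z\in\Sigma$. As $L_z$ is connected and not a circle, an embedded circle in the link of $T'$ contains a branch point $p$ of $L_z$. It also contains an antipode $q$ of $p$. Since $d(p,q)$ equals the diameter, each branch at $p$ begins a path of length $\pi$ to $q$. These paths are disjoint by the girth bound, so $q$ is also a branch point. Thus $z$ is the midpoint of a short geodesic contained in $\Sigma$. The strictly convex function $d(v_0',\cdot)^2$ then has no maximum on $\Sigma$, so $\Sigma$ is empty.

It follows that $T'$ is a compact surface with boundary $\Delta$. It is connected because $\tilde Y$ has no nonzero finite 2-cycle. Its links are full circles or arcs of length at most $\pi$, so its shortest paths are local geodesics of $\tilde Y$. Hence $T'$ is convex, and is a disc. ∎

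Glue the discs $T'$ together in the pattern of $\tilde X$. The resulting complete space maps equivariantly to $\tilde Y$, and the map is bijective on links. At vertices this is Proposition 4.4. Along an edge, the triangles of $\tilde X$ and the pages of $\tilde Y$ are both indexed by the branches of the link at an endpoint. The map is therefore a locally isometric covering [BH99, I.3.28], and hence an isometry.

We may now regard $X$ and $Y$ as one complex with two metrics $g_1$ and $g_2$. Edges are geodesics of the same length for both. The triangles of $g_2$ may be only piecewise smooth, but they have no cone points. From here on, "vertex" refers to this common cell structure.

## 6. The Liouville current

Take two copies $T^\pm$ of each triangle of $X$. If the sides attached to an edge are $s_1,\dots,s_k$, glue $s_j^+$ to $s_{j+1}^-$, with indices mod $k$. Since $k\ge2$, this gives a closed surface mapping onto $X$, in which adjacent triangles are never folded onto each other. Its vertex links map to closed reduced paths, so its cone angles are at least $2\pi$ for both metrics.

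Fix a component. With its vertices removed it has negative Euler characteristic and free fundamental group. By residual finiteness, it has a finite orientable branched cover $S$ which branches at every vertex. Let $h_1,h_2$ be the pullbacks of $g_1,g_2$ to $S$. All vertices now have cone angle $>2\pi$, the genus of $S$ is at least two, and both metrics make $\tilde S$ a CAT(0) plane.

A *corridor* is a sequence of triangles of $\tilde S$ in which each shares an edge with the next, consecutive shared edges being different. Gluing along these edges only, we obtain a polygon $P$. It is CAT(0) for both metrics, and all its vertices lie on its boundary.

**Lemma 6.1.** *The distance in a corridor between two of its vertices is the same for $h_1$ and $h_2$.*

*Proof.* Call two vertices *visible* if the shortest path between them contains no other vertex. This path then maps to a geodesic of $\tilde X$ or $\tilde Y$. If a pair is visible for both metrics, the two paths therefore have the same length. By Proposition 4.4, their directions at each end correspond under $\phi$.

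Consider the $h_1$-shortest path between two vertices, and let $c_0,\dots,c_k$ be the vertices on it. Suppose that each pair $c_j,c_{j+1}$ is also $h_2$-visible. The $h_1$-angle inside $P$ at each intermediate $c_j$ is at least $\pi$. It is the length of a reduced path in a link of $\tilde X$, and the $h_2$-angle is the length of its image under $\phi$. So the $h_2$-angle is also at least $\pi$. The $h_2$-path through $c_0,\dots,c_k$ is thus a geodesic of $P$, of the same length. The same holds with the metrics exchanged.

It remains to see that visibility does not depend on the metric. We induct on the size of the smallest subcorridor containing the two vertices. Vertices of one triangle are visible for both metrics. If a pair is not visible for one metric, then $k\ge2$ above, and each pair $c_j,c_{j+1}$ lies in a smaller subcorridor. By induction the previous paragraph applies, so the pair is not visible for the other metric either. ∎

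A *line* is a complete oriented geodesic of $\tilde S$ that misses the vertices. Almost every unit vector generates a line. The lines crossing a geodesic segment from right to left have coordinates $(s,\theta)$, given by position and angle. The *Liouville current* $\mu_i$ of $h_i$ is the measure on lines with density $\sin\theta\,ds\,d\theta$.

This density is invariant under the geodesic flow in each smooth piece, and it is the same on the two sides of a geodesic edge. So $\mu_i$ is well defined. The volume on the unit tangent bundle is the product of $\mu_i$ with arc length.

**Lemma 6.2.** *For either metric, almost no line bounds a flat strip.*

*Proof.* Fix $\varepsilon>0$, and let $Z$ be the set of vectors whose line has a flat strip of width $\varepsilon$ on its left. If $Z$ has positive volume, its intersection with some unit tangent circle has a density point. Given $N$, we can then find directions $\theta_0<\dots<\theta_k$ in $Z$ on this circle, with $\alpha=\theta_k-\theta_0<1$ and all gaps at most $\alpha/N$.

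The strip belonging to $\theta_j$ contains the Euclidean sector of radius $\varepsilon N/\alpha$ between $\theta_j$ and $\theta_{j+1}$. Together these form a Euclidean sector of angle $\alpha$, which contains a ball of radius $\varepsilon N/4$ with no vertex. This is impossible for large $N$. ∎

The *itinerary* of a line is the sequence of edges that it crosses.

**Proposition 6.3.** *There is a $\pi_1(S)$-equivariant measure isomorphism $\Phi$ from $\mu_1$ to $\mu_2$ which preserves itineraries.*

*Proof.* Consider the lines that enter a corridor $P$ through a side $[a,b]$ of its first triangle and leave through a side $[c,d]$ of its last, with $a$ and $c$ on their left. We claim that they have measure
$$d_P(a,d)+d_P(b,c)-d_P(a,c)-d_P(b,d).\tag{6.1}$$
Indeed, a chord of $P$ missing the vertices meets the shortest path between two vertices at most once, and does so exactly when it separates them. Integrating the density, the oriented chords separating two vertices have measure four times their distance. In the signed count corresponding to (6.1), a chord joining $[a,b]$ to $[c,d]$ contributes $2$, and every other chord contributes $0$. Allowing for the two orientations gives the claim.

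By Lemma 6.1, $\mu_1$ and $\mu_2$ induce the same measure on cylinder sets of itineraries, and hence on the space of itineraries. Two distinct lines with the same itinerary stay a bounded distance apart, so they bound a flat strip [BH99, II.2.13]. By Lemma 6.2, each itinerary map is injective off a null set. This gives $\Phi$. ∎

The map $\Phi$ commutes with reversal and preserves endpoints on the circle at infinity of $\tilde S$. Two lines cross exactly when their endpoints are linked. So $\Phi$ preserves crossings and their signs.

## 7. Angle correspondence

This section is Otal's argument [Ota90], used almost everywhere as in [HP97] and [Con18]. We shorten its last step by working with a single convex function.

Let $\gamma_w$ be the line generated by an $h_1$-unit vector $w$, and let $R_\theta$ denote rotation by $\theta\in(0,\pi)$. Define $\theta'(w,\theta)\in(0,\pi)$ to be the $h_2$-angle from $\Phi\gamma_w$ to $\Phi\gamma_{R_\theta w}$. Rotations preserve volume, so for each $\theta$ this is defined for almost all $w$. It descends to $T^1S$, on which we use the normalized volume $m$.

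**Proposition 7.1.** *We have $\theta'(w,\theta)=\theta$ almost everywhere.*

*Proof.* Consider positively crossing pairs of lines modulo $\pi_1(S)$. For either metric, such a pair is described by a unit vector and an angle, and $\mu_i\times\mu_i$ becomes the product of the volume with $\sin\theta\,d\theta$. Since $\Phi\times\Phi$ preserves this finite measure, $\theta'$ and $\theta$ have the same distribution under $\sin\theta\,d\theta\,dm$.

Put $\psi(\theta)=\int\theta'(w,\theta)\,dm-\theta$. Reversing a line gives $\theta'(R_\theta w,\pi-\theta)=\pi-\theta'(w,\theta)$. Hence $\psi(\pi-\theta)=-\psi(\theta)$, and $\int_0^\pi\psi=0$.

Let $\alpha_1,\alpha_2,\alpha_3>0$ have sum $\pi$. The images under $\Phi$ of the lines generated by $w$, $R_{\alpha_1}w$ and $R_{\alpha_1+\alpha_2}w$ bound a triangle, possibly reduced to a point. Its angles are
$$\theta'(w,\alpha_1),\qquad\theta'(R_{\alpha_1}w,\alpha_2),\qquad\theta'(R_{\alpha_1+\alpha_2}w,\alpha_3).$$
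Their sum is at most $\pi$, because $\tilde S$ is CAT(0). Averaging over $w$ gives $\psi(\alpha_1)+\psi(\alpha_2)+\psi(\alpha_3)\le0$. Integrating over all such triples gives $\int_0^\pi(\pi-\theta)\psi(\theta)\,d\theta\le0$. Therefore
$$\int_0^\pi\Big(\theta-\frac\pi2\Big)\psi(\theta)\,d\theta\ge0 .$$

Let $E$ be a primitive of the strictly increasing function $(\theta-\pi/2)/\sin\theta$. It is strictly convex, with only logarithmic growth at $0$ and $\pi$. Thus
$$0=\iint\big(E(\theta')-E(\theta)\big)\sin\theta\,d\theta\,dm\ \ge\ \iint E'(\theta)(\theta'-\theta)\sin\theta\,d\theta\,dm=\int_0^\pi\Big(\theta-\frac\pi2\Big)\psi(\theta)\,d\theta\ \ge\ 0 .$$
Equality holds throughout, and strict convexity gives $\theta'=\theta$ almost everywhere. ∎

## 8. Building the isometry

**Lemma 8.1.** *For almost every line $\gamma$ there is an orientation-preserving isometry $\gamma\to\Phi\gamma$ which sends $\gamma\cap\sigma$ to $\Phi\gamma\cap\Phi\sigma$ for almost every line $\sigma$ crossing $\gamma$.*

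*Proof.* Parametrize $\gamma$ and $\Phi\gamma$ by arc length. By Proposition 7.1, $\Phi$ acts on the lines crossing $\gamma$ positively as $(s,\theta)\mapsto(t(s,\theta),\theta)$. For almost every $\theta$, the map $t(\cdot,\theta)$ preserves Lebesgue measure.

Two lines crossing a geodesic at the same angle and at different points are disjoint, by the bound on angle sums. Their order along it is then determined by their endpoints at infinity, which $\Phi$ preserves. So $t(\cdot,\theta)$ is increasing on a set of full measure, and $t(s,\theta)=s+c(\theta)$ almost everywhere.

Suppose $c$ is not essentially constant. Choose typical $\theta_1<\theta_2$ with $c(\theta_1)\ne c(\theta_2)$. For almost every $s$, the images of the lines $(s,\theta_1)$ and $(s,\theta_2)$ meet at angle $\theta_2-\theta_1$. With $\Phi\gamma$ they bound a nondegenerate triangle of angle sum $\pi$, which is therefore Euclidean [BH99, II.2.9].

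These triangles are congruent and lie on one side of $\Phi\gamma$. Their bases have endpoints $s+c(\theta_1)$ and $s+c(\theta_2)$. As $s$ varies they cover a flat strip along $\Phi\gamma$. By Lemma 6.2, this happens for almost no $\gamma$. ∎

**Proposition 8.2.** *There is an isometry $F:(\tilde S,h_1)\to(\tilde S,h_2)$ fixing every vertex.*

*Proof.* For almost every crossing pair, the two isometries from Lemma 8.1 agree at the crossing point. By Fubini's theorem they define a map $F$ almost everywhere on $\tilde S$, which restricts to the given isometry almost everywhere on almost every line.

Let $U$ be a ball without vertices. The exponential map takes null sets to null sets, so $F$ preserves the distance between almost every pair of points of $U$. Let $U_0$ be the full measure set of points whose distance to almost every point of $U$ is preserved. Any point of $U_0$ can be approximated by points whose distances to two given points of $U_0$ are preserved. By the triangle inequality, $F$ preserves all distances in $U_0$.

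Thus $F$ agrees almost everywhere with a map that is locally distance preserving away from the vertices. Paths can be pushed off the vertices with arbitrarily small change in length, so $F$ extends to a 1-Lipschitz map of $\tilde S$. Exchanging the metrics gives a 1-Lipschitz inverse. So $F$ is an isometry.

For almost every $\gamma$, the map $F$ takes $\gamma$ to $\Phi\gamma$ and its left side to the left side of $\Phi\gamma$, since signs of crossings are preserved. A vertex $a$ lies on the same side of $\gamma$ as of $\Phi\gamma$, because the itineraries agree. Hence almost no $h_2$-line separates $a$ from $F(a)$. This forces $F(a)=a$. ∎

*Proof of Theorem 1.* The isometry of Proposition 8.2 fixes the vertices, so it maps each triangle of $\tilde S$ to itself. Every triangle $T$ of $X$ is covered by a triangle of one of the surfaces $S$. We therefore obtain an isometry $(T,g_1)\to(T,g_2)$ fixing the corners.

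Choose one such isometry for each $T$. They preserve arc length along the edges, so they fit together to give an isometry $X\to Y$. It lifts to an equivariant isometry $\tilde X\to\tilde Y$ extending $v\mapsto v'$, and so it induces $\varphi$. ∎

*Proof of Corollary 2.* (a) A link of girth at least $2\pi+4\delta$ is wide, since its reduced paths of length $\pi+2\delta$ are minimizing.

Suppose $\tilde X$ contained a flat plane. The plane would meet some open triangle in a nonempty open and closed set, and so would contain a vertex. The link of that vertex would contain a circle of length $2\pi$, which is excluded. A proper cocompact CAT(0) space without flat planes is hyperbolic [BH99, III.H.1.5]. So Theorem 1 applies.

(b) The girth condition is clearly open. Given a metric $g$, map each triangle to its Euclidean comparison triangle by a diffeomorphism that is isometric on the sides. Let $g_0$ be the pulled back flat metric, and put $g_t=(1-t)g+tg_0$.

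In coordinates where a side is the curve $s\mapsto(s,0)$, it is a unit speed geodesic exactly when $g_{11}=1$ and $2\partial_1g_{12}=\partial_2g_{11}$ along it. These conditions are preserved by convex combinations, so the sides remain geodesics with the same parametrization.

The cosine of each corner angle is affine in $t$. Since $g$ has negative curvature, its angles are strictly smaller than the comparison angles. So every angle strictly increases with $t$. For small $t>0$ the curvature is still negative, and all vertex links have girth $>2\pi$. ∎

## References

[AB87] R. Alperin and H. Bass, *Length functions of group actions on Λ-trees*, in Combinatorial group theory and topology, Ann. of Math. Stud. 111, 1987.

[BB95] W. Ballmann and M. Brin, *Orbihedra of nonpositive curvature*, Publ. Math. IHÉS 82 (1995), 169–209.

[BF19] J. Beyrer and E. Fioravanti, *Cross ratios on CAT(0) cube complexes and marked length-spectrum rigidity*, arXiv:1903.02447.

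[BH99] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[Bis15] K. Biswas, *On Moebius and conformal maps between boundaries of CAT(−1) spaces*, Ann. Inst. Fourier 65 (2015); arXiv:1203.6212.

[Bis17] K. Biswas, *Circumcenter extension of Moebius maps to CAT(−1) spaces*, arXiv:1709.09110.

[BK85] K. Burns and A. Katok, *Manifolds with non-positive curvature*, Ergodic Theory Dynam. Systems 5 (1985), 307–317.

[BKS16] M. Bestvina, B. Kleiner and M. Sageev, *Quasiflats in CAT(0) 2-complexes*, Algebr. Geom. Topol. 16 (2016).

[BL18] A. Bankovic and C. Leininger, *Marked-length-spectral rigidity for flat metrics*, Trans. Amer. Math. Soc. 370 (2018), 1867–1884.

[CFF92] C. Croke, A. Fathi and J. Feldman, *The marked length-spectrum of a surface of nonpositive curvature*, Topology 31 (1992), 847–855.

[CL19] D. Constantine and J.-F. Lafont, *Marked length rigidity for Fuchsian buildings*, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1503.01321.

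[CM87] M. Culler and J. Morgan, *Group actions on ℝ-trees*, Proc. London Math. Soc. 55 (1987), 571–604.

[Con18] D. Constantine, *Marked length spectrum rigidity in nonpositive curvature with singularities*, Indiana Univ. Math. J. 67 (2018); arXiv:1507.04970.

[Cro90] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990), 150–169.

[HP97] S. Hersonsky and F. Paulin, *On the rigidity of discrete isometry groups of negatively curved spaces*, Comment. Math. Helv. 72 (1997), 349–388.

[Ota90] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990), 151–162.

[Ota92] J.-P. Otal, *Sur la géométrie symplectique de l'espace des géodésiques d'une variété à courbure négative*, Rev. Mat. Iberoamericana 8 (1992), 441–456.

[Wu23] Y. Wu, *Marked length spectrum rigidity for surface amalgams*, arXiv:2310.09968.
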